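\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\kk}{\mathbf k}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

\title{Formal maps of real analytic hypersurfaces without minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^n$ be a real analytic hypersurface which is not Levi-flat, and let $M'\subset\C^N$ be a real analytic set containing no complex curve. We prove that every formal holomorphic map from $M$ into $M'$ converges. The base point may be a nonminimal point of $M$, or even a singular one. The same method gives the convergence of formal equivalences between singular holomorphically nondegenerate hypersurfaces containing no complex hypersurface. It also gives Artin approximation for formal maps from any smooth Levi-nonflat hypersurface into a real algebraic set. An example shows that the first result fails for sources of every codimension greater than one.
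\end{abstract}

\maketitle

\section{Introduction}

By a \emph{formal map} $H:(\C^n,p)\to(\C^N,p')$ we mean an $N$-tuple of formal power series in $z-p$ with constant term $p'$. Let $M$ and $M'$ be real analytic sets through $p$ and $p'$. We write $H:(M,p)\to(M',p')$ if, for each real analytic germ $\rho$ vanishing on $M'$, the series $\rho(H(z),\overline{H(z)})$ lies in the ideal of $\C[[z-p,\bar z-\bar p]]$ generated by the germs vanishing on $M$. A basic problem of CR geometry is to decide when all such maps converge. We solve it here when the source is an arbitrary smooth real analytic hypersurface, and we prove the sufficient condition for singular hypersurfaces as well.

Chern and Moser \cite{CM} proved that formal equivalences of Levi-nondegenerate hypersurfaces converge. Baouendi, Ebenfelt and Rothschild \cite{BER} treated all formal maps between hypersurfaces of $\C^n$ without complex curves. Mir \cite{Mir} proved the convergence of formal equivalences between minimal holomorphically nondegenerate hypersurfaces; see \cite{BMR,Su} for higher codimension. For maps between spaces of arbitrary dimensions there are two main results. In both, $M$ is a real analytic generic submanifold which is \emph{minimal at $p$}.

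i) If $M'$ is real algebraic, every formal map $(M,p)\to(M',p')$ can be approximated to any order by convergent ones (Meylan, Mir and Zaitsev \cite{MMZ}).

ii) If $M'$ contains no complex curve through $p'$, every formal map $(M,p)\to(M',p')$ converges (Lamel and Mir \cite{LM2}, after the strongly pseudoconvex case \cite{LM1}).

The proofs propagate convergence along the Segre sets of $p$, and these fill an open set only if $p$ is a minimal point. Mir asked in \cite{Mir} whether minimality is needed in his theorem. Kossovskiy and Shafikov \cite{KS} showed that it is: there are nonminimal Levi-nonflat hypersurfaces in $\C^2$ which are formally but not biholomorphically equivalent. The convergence results known to us at nonminimal points concern smooth hypersurfaces of the same dimension, under additional hypotheses such as $1$-nonminimality \cite{JL}, Fuchsian type \cite{EKL}, or algebraicity in $\C^2$ \cite{KLS}. We refer to \cite{LM3} for a survey.

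In this paper we show that, for Levi-nonflat hypersurfaces, minimality can be removed from both i) and ii). In ii), smoothness can be removed too. In higher codimension, on the other hand, ii) becomes false if minimality is only assumed on a dense open set.

The proof does not use the Segre sets of $p$. A formal map determines a solution of its own linearized equations, with values in a module of differentials which measures divergence. We show that along a general real arc of $M$ through $p$ this solution satisfies a Fuchsian differential equation, and we conclude by a theorem of Malgrange. To obtain the equation, we replace the images of the Segre varieties of $M$ by their Zariski closures in the target. All the identities satisfied by the map extend to these closures. If the target contains no complex curve, chains of such closures join the origin of the arc to its other points, and this rules out an irregular singularity.

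The link between divergence and irregular singularities is due to Kossovskiy and Shafikov \cite{KS}. Zariski closures were used in mapping problems in \cite{CPS,Mir}, quotients of formal series in \cite{MMZ}, and formal deformations of the map in \cite{LM2}. Our use of derivations is in the spirit of Ax \cite{Ax}.

\section{Statement of main results}\label{s:main}

A \emph{real analytic hypersurface} in $\C^n$, $n\ge2$, will mean a real analytic subset $M$ of an open set, of dimension $2n-1$ at the point $p$ under consideration. Singularities are allowed unless $M$ is said to be smooth. We call $M$ \emph{nonflat at $p$} if $p$ lies in the closure of the set of points near which $M$ is a smooth hypersurface with nonzero Levi form. A smooth connected hypersurface is either Levi-flat or nonflat at all of its points.

\begin{theorem}\label{t:main}
Let $M\subset\C^n$ be a real analytic hypersurface which is nonflat at $p$. Let $M'\subset\C^N$ be a real analytic set containing no complex curve through $p'$. Then every formal map $H:(M,p)\to(M',p')$ is convergent.
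\end{theorem}

The hypothesis on $M'$ holds for strongly pseudoconvex hypersurfaces and, by \cite{DF}, for all compact real analytic sets. To our knowledge the theorem is new even when $M$ is a smooth hypersurface of $\C^2$ and $M'$ is a sphere of large dimension. For smooth sources both hypotheses are necessary.

\begin{corollary}\label{c:iff}
Let $M\subset\C^n$ be a smooth connected real analytic hypersurface, $p\in M$, and let $(M',p')$ be a real analytic germ of positive dimension. All formal maps $(M,p)\to(M',p')$ converge if and only if $M$ is not Levi-flat and $M'$ contains no complex curve through $p'$.
\end{corollary}

The next result extends Mir's theorem \cite[Theorem 2.2]{Mir} to singular hypersurfaces. We call an irreducible germ $(M',p')$ of real analytic hypersurface \emph{holomorphically nondegenerate} if $M'$ is a smooth holomorphically nondegenerate hypersurface at points arbitrarily close to $p'$.

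\begin{theorem}\label{t:equi}
Let $(M,p)$ and $(M',p')$ be germs of real analytic hypersurfaces in $\C^n$. Assume that $(M',p')$ is irreducible and holomorphically nondegenerate, and contains no complex hypersurface through $p'$. Then every formal map $(M,p)\to(M',p')$ whose Jacobian determinant is not identically zero is convergent.
\end{theorem}

For algebraic targets we can allow complex curves.

\begin{theorem}\label{t:alg}
Let $M\subset\C^n$ be a smooth connected real analytic hypersurface which is not Levi-flat, and let $M'\subset\C^N$ be a real algebraic set. For every formal map $H:(M,p)\to(M',p')$ and every integer $k$, there is a convergent map $(M,p)\to(M',p')$ with the same $k$-jet as $H$.
\end{theorem}

By \cite{KS}, Theorem \ref{t:alg} is false for real analytic targets. Finally, Theorem \ref{t:main} is special to codimension one.

\begin{theorem}\label{t:ex}
For every $d\ge2$ there is a connected real analytic generic submanifold $M\subset\C^{2d}$ of codimension $d$ through $0$, minimal on a dense open subset, and a divergent formal map from $(M,0)$ into a strongly pseudoconvex real analytic hypersurface of $\C^3$.
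\end{theorem}

\section{Definitions and preliminaries}\label{s:prelim}

Throughout, $p=0$ and $p'=0$. A bar over a power series conjugates its coefficients. We fix $\rho\in\C\{Z,Z'\}$, with $Z,Z'\in\C^N$, such that $\rho(Z,\bar Z)$ is real and has zero set $M'$ near $0$.

\subsection{Real analytic hypersurfaces}\label{s:hyp}
By the uniformization theorem \cite[Theorem 0.1]{BM}, $M$ is near $0$ the image of a $(2n-1)$-dimensional real analytic manifold under a proper real analytic map. Take regular values tending to $0$ in the smooth $(2n-1)$-dimensional part of $M$, at which the Levi form is nonzero if $M$ is nonflat. At a limit point of their preimages we obtain a real analytic germ
\[
\phi:(\R^{2n-1}_y,0)\to(M,0)
\]
of generic rank $2n-1$. If $M$ is smooth, we take for $\phi$ a local parametrization.

Let $F$ be the quotient field of $\C[[y]]$. We regard $z=\phi(y)$ and $f=H\circ\phi$ as vectors with entries in $F$; thus $\rho(f,\bar f)=0$. A real hypersurface is generic, so the complexification of $\phi$ has generic rank $n$. A formal series converges if its composition with a convergent, generically submersive map converges \cite{EH}. Hence \emph{$H$ converges as soon as $f$ does}.

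A vector field is a linear combination of the $\partial/\partial y_j$ over $F$. Let $\bar L_1,\dots,\bar L_{n-1}$ be a basis, with convergent coefficients, of the vector fields which annihilate $z$, and let $L_j$ be their conjugates. These $2n-2$ fields are independent. Choose also vector fields $X_1,\dots,X_n$ with $X_iz_j=\delta_{ij}$. The field of \emph{CR elements}
\[
K=\{a\in F:\bar L_1a=\dots=\bar L_{n-1}a=0\}
\]
contains the components of $f$. Since $[\bar L_j,X_i]$ and $X-\sum(Xz_i)X_i$ annihilate $z$, we have
\begin{equation}\label{e:X}
X_iK\subset K,\qquad Xa=\sum_i(Xz_i)X_ia\quad(a\in K)
\end{equation}
for every vector field $X$.

Let $T=\sum y_j\,\partial/\partial y_j$. We may assume that $T$, the $L_j$ and the $\bar L_j$ form a basis of the vector fields. Indeed, let $\theta\ne0$ be a convergent $1$-form annihilating the $L_j$ and $\bar L_j$, and suppose that $\theta(T)=0$. Choose real vectors $v\neq0$ and $v'$ with $\theta(tv)v'\not\equiv0$, and put $\gamma(t)=tv+t^kv'$. Then $\theta(\gamma)\,t\gamma'=(k-1)t^k\theta(\gamma)v'\not\equiv0$ for large $k$, and it suffices to take $\gamma$ as a coordinate axis.

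If $M$ is nonflat at $0$, some bracket $[\bar L_j,L_i]$ has a nonzero component along $T$. In that case $K\cap\bar K=\C$.

Put $\kk=\C((t))$ and $\delta=t\,d/dt$. A statement holds \emph{for general $v$} if it holds for all $v\in\R^{2n-1}$ outside a countable union of proper algebraic subsets. Given countably many nonzero elements $a\in F$, the restrictions
\[
a_v=a(tv)\in\kk
\]
are defined and nonzero for general $v$. Restriction commutes with conjugation, and $(Ta)_v=\delta a_v$. Power series over $F$ are restricted coefficientwise.

\subsection{Some algebra}\label{s:alg}
We begin with two standard facts.

\begin{lemma}\label{l:desc}
If a subspace of $\FF^k$ is stable under some derivations of the field $\FF$, acting componentwise, then they annihilate its reduced echelon basis.
\end{lemma}

\begin{proof}
The derivative of a basis vector lies in the subspace, and all its pivot coordinates vanish.
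\end{proof}

\begin{lemma}\label{l:fuchs}
Let $\partial$ be a derivation of a field $\LL$, and let $\OO$ be a subring containing $\partial g/g$ for all nonzero $g\in\LL$. If a monic operator in $\LL[\partial]$ of order $r$ has $r$ solutions in $\LL$ with nonzero Wronskian, then its coefficients lie in $\OO$.
\end{lemma}

\begin{proof}
By reduction of order, the operator is a product of $r$ factors of the form $\partial-\partial g/g$. Moreover $\partial\OO\subset\OO$.
\end{proof}

We shall use the following properties of a complete Noetherian local domain \cite{Mat}. It is universally catenary. Its integral closure in a finite extension of its quotient field is a finite module over it and is a local ring.

Let $s=(s_1,\dots,s_q)$, and let $h(t,s)\in\kk[[s]]^a$ satisfy $h(t,0)\in(t\C[[t]])^a$. Taylor expansion at $h(t,0)$ defines a homomorphism
\[
\C[[t,Y]]\to\kk[[s]],\qquad\Phi\mapsto\Phi(t,h).
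\]
Its image, denoted by $\C[[t,h]]$, is a complete Noetherian local domain. We say that $h$ is \emph{adapted} if in addition $s_1,\dots,s_q\in\C[[t,h]]$. In that case the ideals $(s_1,\dots,s_i)$ of $\kk[[s]]$ contract to distinct primes. So the kernel of evaluation at $s=0$, which maps $\C[[t,h]]$ onto $\C[[t]]$, has height at least $q$, and
\begin{equation}\label{e:dim}
\dim\C[[t,h]]\ge q+1.
\end{equation}

\begin{lemma}\label{l:dim}
Let $h\in\kk[[s]]^a$ be adapted, let $h^*\in\kk[[s]]^b$, and put $S=\C[[t,h]]$. Assume that $(h,h^*)$ satisfies $a+b-q$ equations $G_j\in\C[[t,Y]][Y^*]$ whose gradients in $(Y,Y^*)$ are independent at $s=0$. Then $\dim S=q+1$. Moreover the field $\Frac S[h^*]$ is finite over $\Frac S$ and is stable under the $\partial/\partial s_i$.
\end{lemma}

\begin{proof}
Write $s_i=\sigma_i(t,h)$. The gradients of the $G_j$ annihilate $\partial(h,h^*)/\partial s$, while those of the $\sigma_i$ send it to the identity matrix. So the $G_j$ and the $\sigma_i$ together have an invertible Jacobian matrix at $s=0$. The stability follows from Cramer's rule.

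The kernel of the evaluation $\C[[t,Y]][Y^*][1/t]\to\kk$ at $s=0$ is generated by $Y-h(t,0)$ and $Y^*-h^*(t,0)$. By Nakayama's lemma it is locally generated by the $G_j$ and the $\sigma_i$. Hence the kernel $\mathfrak n$ of $S[h^*]\to\kk$ is locally generated by $q$ elements. The primes $\mathfrak n$ and $\mathfrak n\cap S$ both have residue field $\kk$, so the dimension formula \cite[Theorem 15.6]{Mat} gives
\[
q\ge\operatorname{ht}\mathfrak n=\operatorname{ht}(\mathfrak n\cap S)+\operatorname{tr.deg}_SS[h^*].
\]
As $\operatorname{ht}(\mathfrak n\cap S)\ge q$, this height equals $q$ and the transcendence degree is zero. Finally $\dim S=q+1$ because $S$ is catenary.
\end{proof}

\subsection{Complex subvarieties of the target}\label{s:target}
For $m\ge1$, consider the condition
\begin{equation}\tag{$N_m$}
M'\text{ contains no complex analytic germ at $0$ of dimension}\ge m.
\end{equation}
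We recall Milman's theorem \cite{Mil}: a formal holomorphic map $c$ with $c(0)=0$ and $\rho(c,\bar c)=0$ can be approximated to any order by convergent maps with the same properties.

\begin{lemma}\label{l:milman}
Assume $(N_m)$.
\begin{enumerate}
\item[(i)] A formal map $c$ with $c(0)=0$ and $\rho(c(\sigma),\bar c(\sigma'))=0$ has generic rank less than $m$.
\item[(ii)] If $\mathfrak c\subset\C[[Z]]$ is an ideal and $\rho\in(\mathfrak c(Z),\bar{\mathfrak c}(Z'))$, then $\dim\C[[Z]]/\mathfrak c<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we may assume that $c$ converges. In a small polydisc, let $Y_1$ be the set of $Z$ such that $\rho(Z,\overline{c(\sigma)})=0$ for all small $\sigma$. Let $Y_2$ be the set of $Z\in Y_1$ such that $\rho(Z,\bar Z_1)=0$ for all $Z_1\in Y_1$. Then $Y_2$ is complex analytic and lies in $M'$. It contains the image of $c$ because $\rho$ is real. This proves (i).

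In (ii) we may assume that $\mathfrak c$ is prime and not maximal. Normalize the blow-up of the maximal ideal of $\C[[Z]]/\mathfrak c$, and complete at a regular closed point of the exceptional fiber. This gives a formal map $c$ which annihilates $\mathfrak c$ and has generic rank $\dim\C[[Z]]/\mathfrak c$. Now apply (i).
\end{proof}

The next proposition is the geometric part of the proof. One should think of $h(t,\cdot)$ as a Segre variety depending on the point $t$ of an arc. Part (ii) says that $\tau$ can reach the origin while $t$ does not.

\begin{proposition}\label{p:geom}
Assume $(N_m)$. Let $s,s'\in\C^m$, let $h\in\kk[[s]]^N$ be adapted, and let $\Lambda\in\kk[[s,s']]$ vanish for $s=0$ and for $s'=0$. Put
\[
\tau=te^{\Lambda},\quad h'=\bar h(\tau,s'),\quad R=\C[[t,h]],\quad S=\C[[t,\tau,h,h']],
\]
and suppose that $\rho(h,h')=0$.
\begin{enumerate}
\item[(i)] We have $\Lambda\ne0$.
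\item[(ii)] If $\dim R=m+1$ and $\dim S=2m+1$, then some minimal prime of $\tau S$ does not contain $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $R=\C[[t,Z]]/\mathfrak a$ and $R/tR=\C[[Z]]/\mathfrak c$. By the formal division theorem, there is a set $\Delta$ of exponents such that each element of $R/tR$ is represented by a unique series supported in $\Delta$. Since $t$ is not a zero divisor, each element of $R$ is represented by a unique series $\sum_{\alpha\in\Delta}c_\alpha(t)Z^\alpha$. Applying this to the coefficients of $\rho$ as a series in $Z'$, we get
\[
\rho\equiv\sum_{\alpha\in\Delta}Z^\alpha c_\alpha(t,Z')\pmod{\mathfrak a\,\C[[t,Z,Z']]}.
\]
Suppose that $\Lambda=0$. Let $c_{\alpha\beta}\in\kk$ be the coefficient of $(s')^\beta$ in $c_\alpha(t,\bar h(t,s'))$. For fixed $\beta$, the orders of their poles are bounded independently of $\alpha$, and $\sum_\alpha c_{\alpha\beta}Z^\alpha$ vanishes on $h$. By uniqueness all the $c_{\alpha\beta}$ vanish, so $c_\alpha\in\bar{\mathfrak a}$. Setting $t=0$ gives $\rho\in(\mathfrak c(Z),\bar{\mathfrak c}(Z'))$. But $\dim R/tR\ge m$ by \eqref{e:dim}, which contradicts Lemma \ref{l:milman}.

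(ii) Suppose that $t\in\sqrt{\tau S}$. Let $\mathfrak p$ be a minimal prime of $tR$. Then $C=R/\mathfrak p$ is an $m$-dimensional quotient of $\C[[Z]]$. The subring $R'=\C[[\tau,h']]$ of $S$ is isomorphic to $\bar R$, as one sees by setting $s=0$. Let $\mathfrak m'$ be its maximal ideal and $\mathfrak p'$ the prime corresponding to $\bar{\mathfrak p}$.

Choose $x=(x_1,\dots,x_m)$ such that $(t,x)$ is a system of parameters of $R$. Since $t\in\sqrt{\tau S}$, the ring $S/(\mathfrak m',x)S$ is Artinian. Thus the map from the power series ring $R'[[x]]$ to $S$ is finite. It is injective because both rings are domains of dimension $2m+1$.

Setting $s'=0$ gives a retraction $S\to R$ which sends $\mathfrak m'$ into $t\C[[t]]$. Let $\mathfrak s$ be the inverse image of $\mathfrak p$. As $\C[[x]]$ injects into $C$, the prime $\mathfrak s$ lies over $\mathfrak m'[[x]]$. We claim that there is a prime $\mathfrak r\subset\mathfrak s$ lying over $\mathfrak p'[[x]]$.

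To see this, let $\tilde R'$ and $\tilde S$ be the normalizations. The ring $\tilde R'[[x]]$ is the normalization of $R'[[x]]$, so it lies in $\tilde S$. Since $\tilde R'$ is local, $\tilde R'[[x]]$ has only one prime over $\mathfrak m'[[x]]$, and this prime contains a prime over $\mathfrak p'[[x]]$. Lift $\mathfrak s$ to $\tilde S$, apply the going-down theorem to $\tilde R'[[x]]\subset\tilde S$, and contract to $S$. This proves the claim.

We have $\dim S/\mathfrak r=2m$. Also $\tau\in\mathfrak r$, hence $t\in\mathfrak r\cap R\subset\mathfrak p$, and so $\mathfrak r\cap R=\mathfrak p$. Therefore $S/\mathfrak r$ is a quotient of the completed tensor product $C\widehat\otimes_\C\bar C$. By a theorem of Chevalley \cite[7.5.7]{EGA} the latter is a domain. Its dimension is $2m$, so it equals $S/\mathfrak r$. Consequently $\rho$ vanishes in $C\widehat\otimes_\C\bar C$, which contradicts Lemma \ref{l:milman}.
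\end{proof}

\section{Two convergence criteria}\label{s:conv}

Consider the free $\C[[y]]$-module on symbols $[a]$, $a\in\C[[y]]$. Divide it by the submodule generated by the elements
\begin{equation}\label{e:omega}
[\Phi(y,a)]-\sum_i\Phi_{Y_i}(y,a)\,[a_i],
\end{equation}
where $a=(a_1,\dots,a_k)$ is any finite family and $\Phi(y,Y)$ is holomorphic near $(0,a(0))$. Let $\Omega$ be the tensor product of the quotient with $F$, and let $\dd a$ be the class of $[a]$. Then $\dd$ extends to a derivation $F\to\Omega$. It annihilates convergent series and obeys the chain rule for holomorphic functions.

The formula $\partial_{y_j}(b[a])=(\partial_{y_j}b)[a]+b[\partial_{y_j}a]$ sends \eqref{e:omega} to the element of the same form attached to the function $\Phi_{y_j}+\sum\Phi_{Y_i}Y_i'$ and the family $(a,\partial_{y_j}a)$. So the $\partial_{y_j}$ act on $\Omega$, and they commute with each other and with $\dd$. Hence $T$, $L_j$ and $\bar L_j$ commute with $\dd$. Conjugation acts on $\Omega$ by $\overline{\dd a}=\dd\bar a$.

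The same construction in the single variable $t$ gives a $\kk$-vector space $\Omega_t$. The substitution $y=tv$ preserves the form of \eqref{e:omega}. After clearing denominators, we see that an identity $\sum c_i\,\dd a_i=0$ in $\Omega$ implies $\sum c_{i,v}\,\dd a_{i,v}=0$ in $\Omega_t$ for general $v$.

We shall use the following theorem of Malgrange \cite{Mal}. Let $G(t,Y_0,\dots,Y_r)$ be convergent, and let $b\in t\C[[t]]$ solve $G(t,b,\delta b,\dots,\delta^rb)=0$. Suppose that the linearized operator $\sum G_{Y_i}(t,b,\dots,\delta^rb)\delta^i$ is the product of a nonzero element of $\kk$ and a monic operator of order $r$ in $\C[[t]][\delta]$. Then $b$ converges.

\begin{proposition}\label{p:one}
Let $a\in\kk$. If $P\,\dd a=0$ in $\Omega_t$ for some monic $P\in\C[[t]][\delta]$, then $a$ is a convergent Laurent series.
\end{proposition}

\begin{proof}
Multiplying $a$ by a power of $t$, we may assume that $a\in\C[[t]]$. The least order in $t$ of the coefficients of an operator is additive under products. So a monic right factor of $P$ in $\kk[\delta]$ has its coefficients in $\C[[t]]$. We may therefore assume that $P$ has the least order $r$ among the nonzero operators annihilating $\dd a$. Put $\mathbf a=(a,\delta a,\dots,\delta^ra)$.

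For a vector $b$ of series, write $b=j_lb+t^lb^{(l)}$, where $j_lb$ is the Taylor polynomial of degree $l$. If $b(0)=0$, an \emph{equation} for $b$ is a convergent series $G$ with $G(t,b)=0$. Its \emph{gradient} consists of its derivatives with respect to the entries of $b$, evaluated at $(t,b)$.

\emph{Step 1.} Suppose that an equation $G$ for $(b,c)$, with $c$ scalar, has a gradient whose last component is nonzero, of order $\mu$. Then $c$ is a convergent function of $(t,b^{(l)})$ for $l\ge2\mu+2$. (This is the usual step in N\'eron desingularization.) Indeed, Taylor's formula at $(b,c)$ gives
\[
G(t,\,j_lb+t^lY,\,j_{\mu+1}c+t^{\mu+1}Y')\equiv\kappa\,t^{2\mu+1}Y'\pmod{t^{2\mu+2}}
\]
with $\kappa\in\C\setminus\{0\}$. Divide by $t^{2\mu+1}$ and apply the implicit function theorem.

\emph{Step 2.} We show that $\mathbf a^{(l)}$ has a nonzero equation for some $l$. This is clear if two entries of $\mathbf a$ coincide. Otherwise, consider the following property of an integer $l$ and a finite family $x$ in $t\C[[t]]$:
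\begin{itemize}
\item[$(*)$] some nonzero $\kk$-linear combination of gradients of equations for $(\mathbf a^{(l)},x)$ has all its $x$-components equal to zero.
\end{itemize}
The identity $P\,\dd a=0$ results from finitely many elements \eqref{e:omega}, each of which is the gradient of an equation. So $(*)$ holds with $l=0$, where $x$ consists of the other series occurring in these elements, minus their constant terms.

Choose $(l,x)$ satisfying $(*)$ with $x$ as short as possible. Suppose that the gradient of some equation has a nonzero $x_j$-component. By Step 1, $x_j$ is a convergent function of $t$, $\mathbf a^{(l+l')}$ and the $x_i^{(l')}$, $i\ne j$, for some $l'$. Substituting in all equations and using the chain rule, we obtain $(*)$ for a shorter family, which is impossible.

Hence the derivatives of an equation $G$ with respect to $x$ are again equations, and so are its higher derivatives. By Taylor's formula, $G(t,\mathbf a^{(l)},Y)=0$ for an indeterminate $Y$. By $(*)$ we can take $G\neq0$. A nonzero coefficient of $G$, as a series in $Y$, is the required equation.

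\emph{Step 3.} Let $G\neq0$ be an equation for $\mathbf a^{(l)}$. Replacing $G$ by a suitable derivative, we may assume that its gradient $(g_0,\dots,g_r)$ is nonzero. Applying $\dd$ gives $\sum g_i\delta^i\dd a=0$. By the minimality of $r$, we have $\sum g_i\delta^i=g_rP$. Since $(\delta^ia)^{(l)}=(\delta+l)^ia^{(l)}$, the equation $G$ is an analytic differential equation for $a^{(l)}$, with linearization $g_rt^{-l}Pt^l$. Malgrange's theorem applies.
\end{proof}

The second criterion passes from lines to the whole space. It is classical for power series, and we also need it for their quotients.

\begin{proposition}\label{p:lines}
Let $a\in F$, and suppose that $a_v$ converges for general $v$. Then $a$ is a quotient of convergent series. If $a\in\C[[y]]$, then $a$ converges.
\end{proposition}

\begin{proof}
Let $b$ be a denominator of $a$, of order $\mu$, with initial form $b_\mu$. If $a\in\C[[y]]$, take $b=1$. After a real linear change of the coordinates $y=(y_1,y')$, we may assume that $b=\sum_{i\le\mu}\beta_i(y')y_1^i$ with $\beta_\mu=1$. We have
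\[
a_v=\sum_{k\ge0}\frac{P_k(v)}{b_\mu(v)^{k+1}}\,t^{k-\mu},
\]
where $P_k$ is a homogeneous polynomial of degree $(\mu+1)k$. By Baire's theorem, $|P_k|\le C^{k+1}$ for all $k$ on some real cube. Bernstein's inequality then gives $|P_k(y)|\le C_1^{k+1}|y|^{(\mu+1)k}$ for all complex $y$. This settles the case $b=1$.

In general, $\tilde a=\sum P_k/b_\mu^{k+1}$ converges on a domain $C_2|y'|<|y_1|<\varepsilon$. It has there a Laurent expansion $\sum_{j\in\mathbb Z}c_j(y')y_1^j$, with $c_j\in\C\{y'\}$. Since $ba$ is a power series, comparison of homogeneous terms shows that $\sum_i\beta_ic_{j-i}=0$ for all $j<0$. This linear system for $(\beta_i)$ has convergent coefficients and a nonzero formal solution, so it has a nonzero convergent solution $(\beta_i^*)$. Put $b^*=\sum\beta_i^*y_1^i$. The Laurent expansion of $b^*\tilde a$ has no negative powers, so it is a convergent power series $a^*$. Restriction to lines shows that $a=a^*/b^*$.
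\end{proof}

\section{A reflection principle for the linearized equations}\label{s:refl}

No assumption on $M'$ is made in this section. Let $E$ be the quotient field of the symmetric algebra of the $F$-vector space $\Omega$. It contains $F$ and $\Omega$, and the $\partial_{y_j}$ and the conjugation extend to it. The letter $\FF$ stands for $F$ or $E$. We denote by $K_\FF$ the subfield of $\FF$ annihilated by the $\bar L_j$, so that $K_F=K$. Formula \eqref{e:X} holds for $K_E$ as well.

\subsection{Relations and derivations}
A \emph{list} over $\FF$ is a vector $u\in K_\FF^k$ whose first $N$ entries are those of $f$. Let $u$ be a list and let $u'$ be the conjugate of a list. A \emph{kernel} in $(u,u')$ is an element
\[
\Psi(U,U')\in\C\{Z,Z'\}[U_*,U'_*],\qquad U=(Z,U_*),\quad U'=(Z',U'_*),
\]
where $U$ and $U'$ have the lengths of $u$ and $u'$. Its \emph{value} is $\Psi(u,u')\in\FF$. A kernel with value zero is a \emph{relation}. Lists may be lengthened freely. Derivatives such as $\Psi_U$ are evaluated at $(u,u')$ when no argument is shown. For a relation we have $\Psi_UTu=-\Psi_{U'}Tu'$, and we call the relation \emph{transversal} if this element is nonzero.

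\begin{lemma}\label{l:trans}
Either there is a transversal relation over $F$, or $\rho(H(z),\bar H(\zeta))=0$ in $\C[[z,\zeta]]$.
\end{lemma}

\begin{proof}
Suppose that there is none, and let $\Psi$ be a relation. Then $\Psi_UXu=0$ for $X=L_j$, $\bar L_j$ and $T$, hence for $X=X_i$. By \eqref{e:X}, the identity $\Psi_UX_iu=0$ is a relation for the list $(u,X_iu)$. In the same way $\Psi_{U'}\bar X_iu'=0$ is a relation. Starting from $\rho$ and iterating, we find that all derivatives of $\rho(H(z),\bar H(\zeta))$ vanish for $(z,\zeta)=(\phi,\bar\phi)$. In particular they vanish at the origin.
\end{proof}

A $\C$-derivation of $\FF$ is \emph{admissible} if it obeys the chain rule on the elements $\Phi(f,\bar f)$, $\Phi\in\C\{Z,Z'\}$. It then obeys the chain rule on the values of all kernels. Admissible derivations form an $\FF$-vector space which contains the vector fields and is stable under brackets and conjugation.

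Let $\V=\V_\FF$ be the space of admissible derivations which annihilate $\bar K_\FF$. It contains the $L_j$. Let $\G=\G_\FF$ be the $\FF$-span of $\V$ and the vector fields. For a list $u$, the spaces $\V u=\{Du:D\in\V\}$ and $\G u$ are subspaces of $\FF^k$. Geometrically, $\V u$ is the tangent space to the Zariski closure of the image under $u$ of a Segre variety.

\begin{lemma}\label{l:key}
Let $u$ be a list over $\FF$.
\begin{enumerate}
\item[(i)] $\V u$ is the common null space of the covectors $\Psi_U$, where $\Psi$ runs over the relations in $(u,u')$ and $u'$ is arbitrary.
\item[(ii)] $\G$ is stable under brackets, and $\G u=\V u+\FF\,Tu$ is spanned by vectors with entries in $K_\FF$.
\item[(iii)] Every element of $\V_F$ extends to an element of $\V_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) One inclusion is the chain rule. Conversely, let $\xi$ be annihilated by all the $\Psi_U$. The values $\Psi(u,u')$, with $u'$ arbitrary, form a ring, and $\Psi(u,u')\mapsto\Psi_U\xi$ is a well defined derivation from this ring to $\FF$. In characteristic zero it extends to a derivation $D$ of $\FF$. Then $D\in\V$ and $Du=\xi$.

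(ii) We have $\G=\V+\sum\FF\bar X_i$. Clearly $[\V,\V]\subset\V$, and $[\V,\bar X_i]\subset\V$ because $\bar X_i$ preserves $\bar K_\FF$. This proves the first assertion. The formula for $\G u$ holds because $L_j\in\V$ and $\bar L_ju=0$. For $D\in\G$ we have $\bar L_j(Du)=[\bar L_j,D]u\in\G u$, so Lemma \ref{l:desc} applies.

(iii) The space of $F$-linear relations among finitely many elements of $\bar K_E$ is stable under the $L_j$. By Lemma \ref{l:desc}, $F$ and $\bar K_E$ are linearly disjoint over $\bar K$. So $D\in\V_F$ extends as $D\otimes1$ to $F\otimes_{\bar K}\bar K_E\subset E$, and from there to $E$.
\end{proof}

For the rest of this section we fix a transversal relation $\Theta$ over $F$.

\subsection{Extension of relations}
Let $D_1,\dots,D_m\in\V_F$, and extend them to elements of $\V_E$. Define ring homomorphisms $A:E\to E[[s]]$ and $B:E\to E[[s',\lambda]]$ by
\[
A=e^{s_1D_1}\cdots e^{s_mD_m},\qquad B=e^{\lambda T}e^{s'_1\bar D_1}\cdots e^{s'_m\bar D_m}.
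\]
For a kernel $\Psi$ over $E$, put $\hat\Psi(s,s',\lambda)=\Psi(Au,Bu')$, defined by Taylor expansion at $(u,u')$. If $\Psi$ is a relation, the chain rule gives $\hat\Psi(s,0,0)=0$ and $\hat\Psi(0,s',0)=0$.

Since $\hat\Theta_\lambda(0)=\Theta_{U'}Tu'\ne0$, there is a unique $\Lambda\in F[[s,s']]$ without constant term such that $\hat\Theta(s,s',\Lambda)=0$. It vanishes for $s=0$ and for $s'=0$. We indicate the substitution $\lambda=\Lambda$ by a superscript $\sharp$; thus $\Psi^\sharp=\Psi(Au,B^\sharp u')$.

The following proposition says that the single relation $\Theta$ controls all the others. It is here that we use the fact that $M$ has codimension one.

\begin{proposition}\label{p:ext}
For every relation $\Psi$ over $E$, we have $\Psi^\sharp=0$.
\end{proposition}

\begin{proof}
Let $J\subset E[[s,s']]$ be the ideal generated by the $\Psi^\sharp$, for all relations $\Psi$. It lies in the maximal ideal. It is therefore enough to show that $J$ is stable under the partial derivatives in $s$ and $s'$.

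Fix a relation $\Psi$. We may assume that $\Psi$ and $\Theta$ are kernels in the same pair $(u,\bar u)$. Let $\xi_1,\dots,\xi_q$ be a basis of $\G_Eu$ with entries in $K_E$. Consider the kernels
\[
\Psi_i=\Psi_U\xi_i,\qquad\Psi_{q+i}=\Psi_{U'}\bar\xi_i\qquad(1\le i\le q)
\]
in the list $(u,\xi_1,\dots,\xi_q)$ and its conjugate, and define $\Theta_i$ likewise. Write $\xi_i\in\V u+a_iTu$ with $a_i\in E$. The values of $\Psi_i$ and $\Psi_{q+i}$ are $a_i\Psi_UTu$ and $-\bar a_i\Psi_UTu$, and similarly for $\Theta$. As $\Theta$ is transversal, we may assume that $\Theta_1$ has a nonzero value. Then $\Theta_1^\sharp$ is a unit, and each $\Theta_1\Psi_i-\Psi_1\Theta_i$ is a relation. Hence
\begin{equation}\label{e:prop}
\Psi_i^\sharp\equiv(\Psi_1^\sharp/\Theta_1^\sharp)\,\Theta_i^\sharp\pmod J,\qquad1\le i\le2q.
\end{equation}

Next, for each $\mu$ we have
\[
\partial_{s_\mu}A=A\circ\big(e^{-s_m\operatorname{ad}D_m}\cdots e^{-s_{\mu+1}\operatorname{ad}D_{\mu+1}}D_\mu\big),
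\]
and the series in parentheses has coefficients in $\G_E$ by Lemma \ref{l:key}. So the first derivatives of $Au$ are linear combinations of the $A\xi_i$. Since $T$ and the $\bar D_\mu$ lie in $\bar\G_E$, the first derivatives of $B\bar u$ are in the same way linear combinations of the $B\bar\xi_i$.

Let $\partial$ be a partial derivative in $s$ or $s'$. By the chain rule there are $C_i\in E[[s,s']]$ such that
\[
\partial\Psi^\sharp=\sum C_i\Psi_i^\sharp,\qquad0=\partial\Theta^\sharp=\sum C_i\Theta_i^\sharp .
\]
Now \eqref{e:prop} gives $\partial\Psi^\sharp\in J$.
\end{proof}

Thus $\iota:\Psi(u,u')\mapsto\Psi^\sharp$ is a well defined ring homomorphism. The constant term of $\iota(b)$ is $b$, so $\iota$ extends to quotients of values of kernels. It coincides with $A$ on $K_E$ and with $B^\sharp$ on $\bar K_E$.

\subsection{The reflection module}
Let $F_1\subset F$ be the field of quotients of values of kernels over $F$. Put $\Omega^+=\Omega\cap K_E$ and $\Omega^-=\Omega\cap\bar K_E$, so that $\dd K\subset\Omega^+$ and $\dd\bar K\subset\Omega^-$. The $F_1$-vector space
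\[
\RR=F_1\Omega^+\cap F_1\Omega^-
\]
is a linearized substitute for the reflection function of \cite{Mir}. For every relation $\Psi$ over $F$,
\begin{equation}\label{e:inR}
\Psi_U\,\dd u=-\Psi_{U'}\,\dd u'\in\RR .
\end{equation}

\begin{lemma}\label{l:R}
For $\omega\in(\Omega^+)^k$, the space $\{b\in F_1^k:b\cdot\omega\in\RR\}$ is spanned by vectors in $K^k$. Consequently $\RR$ is spanned over $F_1$ by $\RR\cap\Omega^+$, and also by $\RR\cap\Omega^-$.
\end{lemma}

\begin{proof}
By \eqref{e:X} and transversality, the injective map $\bar L\mapsto\bar L\bar z$ identifies $\sum F\bar L_j$ with the hyperplane $\{b\in F^n:\sum_ib_i\,\Theta_{U'}\bar X_iu'=0\}$. This hyperplane is defined over $F_1$. So $\sum F\bar L_j$ has a basis of fields $\bar L$ with $\bar L\bar z\in F_1^n$. Such a field annihilates $K_E$ and acts on $\bar K_E$ as $\sum(\bar L\bar z_i)\bar X_i$. It therefore preserves $F_1$, $F_1\Omega^+$, $F_1\Omega^-$ and $\RR$. The first assertion follows from Lemma \ref{l:desc}. The second follows from the first and its conjugate.
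\end{proof}

\subsection{The differential equation}\label{s:slice}
We now specify the derivations $D_\mu$. Let $u\in K^k$ be a list such that $\Theta$ is a kernel in $(u,\bar u)$. Let $l=\dim\V_Fu$, and choose indices $i_1,\dots,i_l$ such that $U_{i_1},\dots,U_{i_l}$ are linear coordinates on $\V_Fu$. For some $m$ with $1\le m\le l$, choose $D_1,\dots,D_m\in\V_F$ with $D_\mu u_{i_\nu}=\delta_{\mu\nu}$ for all $\nu\le l$. We call this a \emph{slice} of $u$ of dimension $m$. Note that $Au_{i_\mu}=u_{i_\mu}+s_\mu$ for $\mu\le m$.

By Lemma \ref{l:key}(i) there are $k-l$ relations whose gradients define $\V_Fu$. Together with the functions $U_{i_\nu}-u_{i_\nu}$, $m<\nu\le l$, they form a system of $k-m$ equations in $U$ with independent gradients, and $Au$ satisfies it. For general $v$, let $\Xi(t,U)$ be the restriction of this system, multiplied by a power of $t$ so as to lie in $\C[[t,Z]][U_*]$. Put
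\[
g(t,s)=(Au)_v,\qquad\tau=te^{\Lambda_v},\qquad g'=\bar g(\tau,s')=(B^\sharp\bar u)_v .
\]
The last equality holds because $(e^{\lambda T}b)_v=b_v(te^\lambda)$ for $b\in F$. Then
\begin{equation}\label{e:sys}
\Xi(t,g)=0,\qquad\bar\Xi(\tau,g')=0,\qquad\Theta(g,g')=0,
\end{equation}
and
\begin{equation}\label{e:s}
s_\mu=g_{i_\mu}-u_{i_\mu,v}(t),\qquad s'_\mu=g'_{i_\mu}-\bar u_{i_\mu,v}(\tau).
\end{equation}

The $2k+1-2m$ equations \eqref{e:sys} have independent gradients in $(\tau,U,U')$ at $s=s'=0$. Indeed, the gradients of the first two groups are independent and annihilate the vector $(t,0,\delta\bar u_v)$, while that of $\Theta$ does not. As in the proof of Lemma \ref{l:dim}, it follows that \eqref{e:sys} and \eqref{e:s} together have an invertible Jacobian matrix.

Let $\LL\subset\Frac\kk[[s,s']]$ be the field generated by the elements $G(t,\tau,g,g')$, for $G\in\C[[t,\tau,Z,Z']][U_*,U'_*]$.

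\begin{proposition}\label{p:ode}
Let $a\in K$ satisfy $\dd a\in\RR$. There is a list $u$ as above with the following property. For every slice of $u$ with $\Lambda\ne0$, there are $c_0,\dots,c_{r-1}\in F$ such that
\begin{equation}\label{e:ode}
T^r\dd a+\sum_{i<r}c_iT^i\dd a=0,
\end{equation}
and such that, for general $v$, the equation
\begin{equation}\label{e:ode2}
p^{(r)}+\sum_{i<r}c_{i,v}(te^\lambda)\,p^{(i)}=0
\end{equation}
has solutions $p_1,\dots,p_r\in\kk[[\lambda]]$ with Wronskian $1$ at $\lambda=0$ and with $p_j(\Lambda_v)\in\LL$.
\end{proposition}

\begin{proof}
Using Lemma \ref{l:R} three times, write finite sums
\[
\dd a=\sum_i\alpha_i\omega'_i,\qquad\omega'_i=\sum_j\beta_{ij}\omega_j,\qquad\omega_j=\sum_\nu\gamma_{j\nu}\omega''_\nu,
\]
with $\omega'_i,\omega''_\nu\in\RR\cap\Omega^-$, $\omega_j\in\RR\cap\Omega^+$, and coefficients in $F_1$. Choose $u$ so long that all these coefficients are quotients of values of kernels in $(u,\bar u)$.

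Apply $B^\sharp$ to the first identity, $\iota$ to the second and $A$ to the third. We have $B(\dd a)=e^{\lambda T}\dd a$, and also $\iota\omega'_i=B^\sharp\omega'_i$, $\iota\omega_j=A\omega_j$ and $A\omega''_\nu=\omega''_\nu$. Hence
\begin{equation}\label{e:transport}
\sum_{i\ge0}\frac{\Lambda^i}{i!}\,T^i\dd a=\sum_\nu Q_\nu\,\omega''_\nu,\qquad Q_\nu=\sum_{i,j}B^\sharp(\alpha_i)\,\iota(\beta_{ij})\,A(\gamma_{j\nu})\in F[[s,s']].
\end{equation}
If $b=\Psi(u,\bar u)$, the restrictions of $B^\sharp b$, $\iota b$ and $Ab$ are
\[
\Psi(u_v(\tau),g'),\qquad\Psi(g,g'),\qquad\Psi(g,\bar u_v(t)).
\]
So $Q_{\nu,v}\in\LL$ for general $v$.

For an $F$-linear form $\ell$ on $\Omega$, put $p_\ell(\lambda)=\sum\ell(T^i\dd a)\lambda^i/i!$. By \eqref{e:transport},
\[
p_\ell(\Lambda)=\sum_\nu Q_\nu\,\ell(\omega''_\nu).
\]
If $\ell$ annihilates the $\omega''_\nu$, then $p_\ell=0$, because $\Lambda\ne0$. Thus all the $T^i\dd a$ lie in the span of the $\omega''_\nu$. This gives \eqref{e:ode}, which we take with $r$ minimal.

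Applying $e^{\lambda T}$ and then $\ell$ to \eqref{e:ode}, we see that $(p_\ell)_v$ solves \eqref{e:ode2}. Moreover $(p_\ell)_v(\Lambda_v)\in\LL$. It remains to let $\ell$ run through $r$ forms dual to the independent elements $\dd a,\dots,T^{r-1}\dd a$.
\end{proof}

\section{Proofs of Theorem \ref{t:main} and Theorem \ref{t:equi}}\label{s:proofs}

In this section lists and relations are taken over $F$, and $\V=\V_F$, $\G=\G_F$. Both theorems will follow from the next statement.

\begin{proposition}\label{p:main}
Let $m\ge1$. Assume that $(N_m)$ holds and that the vectors $L_jf$ span a space of dimension at least $m$. Then there is a transversal relation. Assume moreover that there is a list $u\in K^k$ such that
\begin{equation}\label{e:nd}
\text{the first $N$ entries of every }\xi\in\V u\cap K^k\text{ vanish.}
\end{equation}
Then $H$ converges.
\end{proposition}

\begin{proof}
The map $H$ has generic rank at least $m$. By Lemmas \ref{l:milman} and \ref{l:trans}, there is a transversal relation $\Theta$.

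\emph{Step 1: each component $a$ of $f$ satisfies $\dd a\in\RR$.} The space $\{b\in F_1^k:b\cdot\dd u\in\RR\}$ is spanned by vectors in $K^k$, by Lemma \ref{l:R}. By \eqref{e:inR} it contains $\Psi_U$ for every relation $\Psi$ in $(u,u')$. So by Lemma \ref{l:key}(i) its annihilator in $K^k$ lies in $\V u$. By \eqref{e:nd}, the space contains the first $N$ coordinate vectors, as required.

\emph{Step 2: a prime containing $\tau$ but not $t$.} Fix such a component $a$, and let $u$ now be the list given by Proposition \ref{p:ode}. Since $L_j\in\V$, at least $m$ of the coordinates $Z_i$ are independent on $\V u$. So there is a slice of dimension $m$ with $i_1,\dots,i_m\le N$.

Take $v$ general. Let $h$ and $h'$ consist of the first $N$ entries of $g$ and $g'$, and define $R$ and $S$ as in Proposition \ref{p:geom}. By \eqref{e:s}, both $h$ and $(\tau,h,h')$ are adapted. Apply Lemma \ref{l:dim} to $\Xi$ and to the system \eqref{e:sys}. We find that $\dim R=m+1$ and $\dim S=2m+1$, and that $\LL$ is finite over $\Frac S$ and stable under the $\partial_{s_\mu}$ and $\partial_{s'_\mu}$.

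Proposition \ref{p:ext}, applied to the relation $\rho$, gives $\rho(h,h')=0$. By Proposition \ref{p:geom}, we have $\Lambda\ne0$, and there is a prime $\mathfrak r\subset S$ of height one which contains $\tau$ but not $t$.

\emph{Step 3: a logarithmic derivation.} Let $\tilde S$ be the integral closure of $S$ in $\LL$, and let $\OO$ be its localization at a prime over $\mathfrak r$. This is a discrete valuation ring; let $\pi$ be a uniformizer. Choose $x=(x_1,\dots,x_{2m-1})$ in $S$ such that $(t,x)$ is a system of parameters of $S/\mathfrak r$. The residue field of $\OO$ is then algebraic over the image of $\C[[t,x]]$.

Some nonzero $\LL$-linear combination $\partial_0$ of the $2m$ derivations $\partial_{s_\mu},\partial_{s'_\mu}$ annihilates $x$, and hence $\C[[t,x]]$. By the chain rule and the finiteness of $\tilde S$ over $S$, the set $\partial_0\OO$ lies in a finitely generated $\OO$-submodule of $\LL$. It is not zero, since $s_\mu,s'_\mu\in\OO$. After multiplying $\partial_0$ by a power of $\pi$, we have $\partial_0\OO\subset\OO$ and $\partial_0\OO\not\subset\pi\OO$.

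We claim that $\partial_0\pi$ is a unit. Otherwise $\partial_0$ would induce a nonzero derivation of the residue field which annihilates the image of $\C[[t,x]]$, and this is impossible. Since $\tau\in\pi\OO$, it follows that $\tau/\partial_0\tau$ is a unit times $\pi$. The derivation $\partial=(\tau/\partial_0\tau)\,\partial_0$ therefore satisfies $\partial\tau=\tau$, and $\partial b/b\in\OO$ for all nonzero $b\in\LL$.

\emph{Step 4: conclusion.} As a derivation of $\Frac\kk[[s,s']]$, $\partial$ annihilates $\kk$ and satisfies $\partial\Lambda_v=1$. So the elements $p_j(\Lambda_v)\in\LL$ of Proposition \ref{p:ode} are solutions of the operator $\partial^r+\sum c_{i,v}(\tau)\partial^i$, with nonzero Wronskian. By Lemma \ref{l:fuchs}, $c_{i,v}(\tau)\in\OO$. Since $\tau\in\pi\OO$, this means that $c_{i,v}\in\C[[t]]$.

Restricting \eqref{e:ode} to the line $y=tv$ and using Proposition \ref{p:one}, we see that $a_v$ converges. This holds for general $v$, so $a$ converges by Proposition \ref{p:lines}. Hence $f$ converges, and so does $H$.
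\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If all the $L_jf$ vanish, then $f=0$ because $K\cap\bar K=\C$, and there is nothing to prove. Otherwise Proposition \ref{p:main} applies with $m=1$. Let $\Theta$ be a transversal relation in $(u,\bar u)$. We verify \eqref{e:nd} for this list.

Let $\xi\in\V u\cap K^k$, and put $u^0=u$, $u^1=\xi$. We construct $u^2,u^3,\ldots\in K^k$ such that for each $j$ there is $D\in\V$ with $Du^i=u^{i+1}$ for all $i<j$. Suppose that $u^0,\dots,u^j$ have been found. The projection
\[
\G(u^0,\dots,u^j)\to\G(u^0,\dots,u^{j-1})
\]
is onto, and by Lemma \ref{l:key} both spaces are defined over $K$. So there is $u^{j+1}\in K^k$ such that
\[
(u^1,\dots,u^{j+1})=(D+bT)(u^0,\dots,u^j)
\]
for some $D\in\V$ and $b\in F$. Applying $\Theta_U$ to the first block gives $b\,\Theta_UTu=0$. Thus $b=0$, which completes the induction.

Let $f^i$ consist of the first $N$ entries of $u^i$, and put $h(s)=\sum f^is^i/i!$. Take $D$ as above and $\mu,\nu\le j$. Since $D$ annihilates $\bar K$ and $\bar D$ annihilates $K$,
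\[
\partial_{s'}^\nu\partial_s^\mu\,\rho(h(s),\bar h(s'))\big|_{s=s'=0}=\bar D^\nu D^\mu\big(\rho(f,\bar f)\big)=0 .
\]
Hence $\rho(h(s),\bar h(s'))=0$. Suppose that $f^1\ne0$. For general $v$, the series $h_v$ becomes adapted once a suitable component of $h_v-f_v$ is taken as the new variable $s$. This contradicts Proposition \ref{p:geom}(i). So $f^1=0$, which is \eqref{e:nd}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:iff}]
Sufficiency is Theorem \ref{t:main}. For necessity, let $b\in t\R[[t]]$ be divergent. If $c$ is a nonconstant convergent curve with $c(0)=0$, then $c\circ b$ diverges (see \cite[Proposition 4.2]{Mir}). If $M'$ contains a complex curve through $0$, let $c$ parametrize it. If $M$ is Levi-flat, write $M=\{\Ima z_n=0\}$ and let $c$ be a nonconstant real analytic arc in $M'$. In both cases $c(b(z_n))$ sends $M$ into $M'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:equi}]
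Take for $\rho$ a generator of the ideal of $M'$. It is irreducible in $\C\{Z,Z'\}$, since $M'$ is irreducible of dimension $2n-1$. By the hypothesis on the Jacobian, the $n-1$ vectors $L_jf$ are independent and $(f,\bar f)$ has generic rank $2n-1$. So the prime ideal of all $\Phi\in\C\{Z,Z'\}$ with $\Phi(f,\bar f)=0$ has height at most one, and it equals $(\rho)$.

Consider the vector fields $\rho_{Z'_i}\partial_{Z'_j}-\rho_{Z'_j}\partial_{Z'_i}$. A smooth holomorphically nondegenerate hypersurface is finitely nondegenerate, of order at most $n-1$, on a dense set \cite[Chapter XI]{BERb}. Hence, among the covectors obtained by applying at most $n-1$ of these fields to $\rho_Z$, there are $n$ whose determinant is not in $(\rho)$. Their values at $(f,\bar f)$ are independent.

The vectors $\bar L_j\bar f$ span the null space of $\rho_{Z'}(f,\bar f)\neq0$. So along $(f,\bar f)$ each of the above fields acts as a linear combination of the $\bar L_j$. Now let $\xi\in\V f\cap K^n$. Then $\rho_Z(f,\bar f)\xi=0$. Applying these combinations, which annihilate $\xi$, we obtain $\xi=0$. Thus \eqref{e:nd} holds with $u=f$, and Proposition \ref{p:main} applies with $m=n-1$.
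\end{proof}

\section{Algebraic targets and higher codimension}\label{s:last}

Suppose that $\rho$ is a polynomial. Then \S\ref{s:refl} holds, with the same proofs, if no variables are treated as analytic. In this version a list is any finite family in $K_\FF$, kernels are polynomials, and all $\C$-derivations are admissible. The field $\LL$ of \S\ref{s:slice} becomes $\LL_0(g,g')$, where $\LL_0=\Frac\C[[t,\tau]]$. We use this version below.

\begin{proposition}\label{p:alg}
Assume that $M$ is nonflat at $0$ and that there is a transversal polynomial relation $\Theta$ over $F$. If $a\in K$ and $\dd a\in\RR$, then $a$ is a quotient of convergent series.
\end{proposition}

\begin{proof}
Let $u$ be given by Proposition \ref{p:ode}. Applying $\bar L_j$ to $\Theta_UL_iu=0$ gives
\[
\Theta_{UU'}(L_iu,\bar L_j\bar u)=-\Theta_U[\bar L_j,L_i]u .
\]
The right side is nonzero for some $i,j$, since $M$ is nonflat and $\Theta$ is transversal. In particular $\V_Fu\neq0$. Take a slice of the maximal dimension $m=\dim\V_Fu$. The vectors $D_\mu u$ span $\V_Fu$, so some $\Theta_{UU'}(D_\mu u,\bar D_\nu\bar u)$ is nonzero. This is the coefficient of $s_\mu s'_\nu$ in $\hat\Theta(s,s',0)$. Hence $\Lambda\ne0$.

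Take $v$ general. Since $\Lambda_v\ne0$, the ring $\C[[t,\tau]]$ is a power series ring in two variables. We claim that the elements $p_j(\Lambda_v)$ are algebraic over $\LL_0$. It suffices to show that they are annihilated by every derivation $\eta$ of $\LL$ over $\LL_0$. Put
\[
\eta^*=\sum_\mu\eta(s_\mu)\,\partial_{s_\mu}+\eta(s'_\mu)\,\partial_{s'_\mu}.
\]
Apply $\eta$ and $\eta^*$ to \eqref{e:sys} and \eqref{e:s}. As the Jacobian matrix is invertible, they agree on $\tau$, $g$ and $g'$. So $\eta^*\tau=0$, and $\eta^*=\eta$ on $\LL$. Then $\eta^*\Lambda_v=0$, and the claim follows.

The field generated over $\LL_0$ by the $p_j(\Lambda_v)$ therefore embeds in the field of Puiseux series in $\tau$ over an algebraic closure of $\kk$. The derivation $\tau\,\partial/\partial\tau$ of $\LL_0$ extends uniquely to algebraic extensions, so it acts on the $p_j$ as $d/d\lambda$. Apply Lemma \ref{l:fuchs} to \eqref{e:ode2}, with $\OO$ the ring of Puiseux series of nonnegative order. We get $c_{i,v}\in\C[[t]]$, and Propositions \ref{p:one} and \ref{p:lines} complete the proof.
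\end{proof}

\begin{proof}[Proof of Theorem \ref{t:alg}]
If there is no transversal relation, the theorem follows from Lemma \ref{l:trans} and Milman's theorem. Assume that there is one. Write $\rho(Z,\bar Z)=\alpha(Z)\cdot\overline{\beta(Z)}$, where $\alpha,\beta:\C^N\to\C^q$ are holomorphic polynomial maps. For a subspace $P\subset K^q$, let
\[
P^\circ=\{b\in K^q:a\cdot\bar b=0\text{ for all }a\in P\}.
\]
Put $P_1=(K\beta(f))^\circ$ and $P_2=P_1^\circ$. Then $P_1=P_2^\circ$, $\alpha(f)\in P_1$ and $\beta(f)\in P_2$.

Let $a$ be a vector of the reduced echelon basis of $P_1$. By Lemma \ref{l:R}, the space $\{c\in F_1^q:c\cdot\dd a\in\RR\}$ is defined over $K$. It contains $\bar P_2$ by \eqref{e:inR}. It also contains the coordinate vectors at the pivots, since the corresponding entries of $a$ are constant. A vector of its annihilator in $K^q$ thus lies in $P_1$ and has zero pivot coordinates, so it is zero. Hence all the entries of $\dd a$ lie in $\RR$.

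By Proposition \ref{p:alg}, the entries of $a$ are meromorphic germs in $y$. The same holds for the reduced echelon basis of $P_2$. Since $M$ is smooth, $z$ is part of a holomorphic coordinate system on $(\C^{2n-1}_y,0)$. A meromorphic germ lying in $K$ does not depend on the other coordinates, so it is a meromorphic germ in $z$.

After clearing denominators, the conditions
\[
\alpha(H(z))\in P_1,\qquad\beta(H(z))\in P_2
\]
therefore form a finite system of holomorphic equations in $(z,H(z))$. By Artin's theorem \cite{A}, it has a convergent solution $H^k$ with the same $k$-jet as $H$. Since $P_2=P_1^\circ$, we have $\rho(H^k,\overline{H^k})=0$ on $M$.
\end{proof}

We finish with the example. As in \cite{KS}, the divergence comes from an irregular singular point, here that of Euler's equation. The second defining equation is used to hide the complex curve from the target.

\begin{proof}[Proof of Theorem \ref{t:ex}]
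Taking products with spheres in $\C^2$, we reduce to $d=2$. The divergent real series $a(w)=1+\sum_{k\ge0}k!\,w^{k+1}$ satisfies $a-w^2a'=1+w$. For real $x$ and $\theta$, put $w_\theta=x/(1+i\theta x)$. Then $\partial_\theta w_\theta=-iw_\theta^2$, so
\[
\partial_\theta\big(e^{i\theta}a(w_\theta)\big)=ie^{i\theta}(1+w_\theta).
\]
Therefore the formal series
\[
G(x,\eta)=\Ima\big(e^{i\eta}a(w_\eta)\big)=\int_0^\eta\Rea\big(e^{i\theta}(1+w_\theta)\big)\,d\theta
\]
converges. It satisfies $G(x,0)=0$ and $G_\eta(0,0)=1$. Let $\eta=\eta(x,|z_1|^2)$ be the real analytic solution of $G(x,\eta)=|z_1|^2$. Define $M\subset\C^4$ near $0$ as the set of points $(z_1,z_2,w_1,w_2)$ with
\[
w_1=\frac{x}{1+i\eta x}\quad(x\in\R),\qquad\Ima w_2=\eta+|z_2|^2 .
\]
This is a real analytic submanifold with tangent space $\C^2\times\R^2$ at $0$, so it is generic of codimension two.

Where $w_1\ne0$, put $\sigma=1/w_1$. In the coordinates $(z_1,\sigma)$ and $(z_2,w_2-\sigma)$, the manifold $M$ is the product of the hypersurfaces
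\[
\Ima\sigma=\eta(1/\Rea\sigma,|z_1|^2),\qquad\Ima(w_2-\sigma)=|z_2|^2 .
\]
Both are Levi-nondegenerate near $z_1=0$. So $M$ is of finite type at some points, and hence minimal on a dense open subset.

On $M$ we have $\Ima(e^{i\eta}a(w_1))=|z_1|^2$, that is,
\[
\sin\big(\eta+\Ima\log a(w_1)\big)=|z_1|^2/|a(w_1)| .
\]
Consequently the divergent formal map
\[
H=\big(z_1a(w_1)^{-1/2},\ z_2,\ w_2+\log a(w_1)\big)
\]
sends $(M,0)$ into the strongly pseudoconvex hypersurface $\Ima Z_3=\arcsin|Z_1|^2+|Z_2|^2$.
\end{proof}

\end{document}
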